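\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\pa}{\partial}
\newcommand{\V}{{\mathcal V}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\kf}{\mathbf{k}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Gr}{\operatorname{Gr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}

\title[K-stability of intersections of quadrics]{On the K-stability of Complete Intersections of Quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Futaki's obstruction~\cite{Fut} to K\"ahler--Einstein metrics was extended to normal Fano varieties by Ding and Tian~\cite{DT}. Its sign on degenerations became Tian's definition of K-stability~\cite{T97}. We now know that a $\mathbb Q$-Fano variety has a K\"ahler--Einstein metric exactly when it is K-polystable~\cite{CDS,T15,LXZ}, and that such varieties form projective moduli spaces~\cite{Xu}. It is still difficult to decide which members of a given family are K-polystable, and what their limits are.

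Lu~\cite{Lu} computed the Futaki invariants of normal complete intersections in order to attack this problem. Let $M\subset\mathbb{CP}^N$ be a normal complete intersection of $s$ quadrics $F_1,\dots,F_s$. Throughout the paper we assume $s\geq2$ and write
\[
n=N-s,\qquad m=N+1-2s=n+1-s .
\]
Then $n=\dim M$ and $K_M^{-1}=\OO(m)$, so the Fano range is $n\geq s$. For a traceless linear vector field $X$ with $XF_i=\kappa_iF_i$, Lu's formula becomes
\begin{equation}\label{lu}
F(X)=-2^{s-1}m^n\,\frac{N+1}{n+1}\sum_{i=1}^s\kappa_i .
\end{equation}
This is a multiple of the Hilbert--Mumford weight of the space spanned by the $F_i$. The formula only sees degenerations inside $\mathbb{CP}^N$, while K-stability involves all test configurations. We prove that in large dimension no other degeneration is needed.

Let $\Gr$ be the Grassmannian of $s$-dimensional spaces of quadratic forms on $\mathbb C^{N+1}$, with the action of $SL_{N+1}$ and the Pl\"ucker polarization. For $\V\in\Gr$, let $M_\V\subset\mathbb{CP}^N$ be the scheme it defines. We have two main results.

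\begin{theorem}\label{moduli}
Suppose that $n\geq 2s^2+s$.
\begin{enumerate}
\item Every K-semistable $\mathbb Q$-Gorenstein degeneration of smooth complete intersections of $s$ quadrics in $\mathbb{CP}^N$ is again a complete intersection of $s$ quadrics in $\mathbb{CP}^N$.
\item $M_\V$ is a K-semistable (resp.\ K-polystable, K-stable) $\mathbb Q$-Fano variety of dimension $n$ if and only if $\V$ is GIT semistable (resp.\ polystable, stable).
\item The stack $[\Gr^{ss}/PGL_{N+1}]$ is a connected component of the K-moduli stack, and $\Gr/\!\!/SL_{N+1}$ is a connected component of the K-moduli space.
\end{enumerate}
\end{theorem}

\begin{cor}\label{futcor}
Suppose that $n\geq 2s^2+s$ and that $M_\V$ is a $\mathbb Q$-Fano complete intersection. For a traceless $X$ that is diagonalizable with integer eigenvalues, let $\kappa_1,\dots,\kappa_s$ be its eigenvalues on the space of lowest weight parts of elements of $\V$. Then $M_\V$ is K-semistable if and only if the right hand side of~\eqref{lu} is nonnegative for all such $X$. It has a K\"ahler--Einstein metric if and only if $\V$ is GIT polystable.
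\end{cor}

For smooth varieties we need only a linear bound on the dimension, within a factor of three of the Fano condition.

\begin{theorem}\label{smooth}
Every smooth complete intersection of $s\geq2$ quadrics of dimension $n\geq 3s$ is K-stable, and hence has a K\"ahler--Einstein metric.
\end{theorem}

For $s=2$ these statements are known in every dimension $n\geq 2$, by Arezzo--Ghigi--Pirola~\cite{AGP}, Mabuchi--Mukai~\cite{MM} and Spotti--Sun~\cite{SS}. K-stability is also known to agree with GIT stability for cubic hypersurfaces; see~\cite{LX,Liu} and the account of the higher dimensional case in~\cite{KLX}. For $s\geq3$ the quadrics cannot in general be diagonalized simultaneously. Here Abban and Zhuang~\cite{AZ} treated smooth threefolds with $s=3$, and Campo, DeVleming and Duarte Guerreiro~\cite{CDD} proved that the \emph{general} member is K-stable, as part of a theorem for all multidegrees. For results on smooth complete intersections of index one, see~\cite{Zh,Hu}.

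It is conjectured that every smooth Fano complete intersection other than a projective space or a quadric is K-stable (see~\cite{CDD}). We do not settle the whole conjecture: equations of higher degree, and quadrics with $n<3s$, are not treated.

Both proofs filter a linear system by the order of vanishing at a moving point. In Theorem~\ref{moduli} this is done on a K-polystable limit, within the moduli continuity method of~\cite{MM,SS,LX,Liu}. A slope estimate for first jets of a limiting hyperplane system is used by K.~Liu and H.~Xu~\cite{KLX} for quartic hypersurfaces; we use jets of all orders. In Theorem~\ref{smooth} the filtration gives a Wronskian, in the spirit of Cartan's proof of the second main theorem~\cite{Ca}. It reduces K-stability to a bound for the Chow weights of the variety of lines through a point. In proving that bound we pair large and small weights, as Benoist~\cite{Be} does in his study of the GIT stability of smooth complete intersections.

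\section{Preliminaries}

A $\mathbb Q$-Fano variety is a complex projective klt variety $Y$ with $-K_Y$ ample. We use the following known results.

\medskip
\noindent(K1) (\cite{Fuj,Li}, see also~\cite{BJ}.) Let $M$ be a Fano manifold with $-K_M\sim mH$. For a prime divisor $E$ over $M$, let $A(E)$ be its log discrepancy, and put
\[
S(E)=\lim_{k\to\infty}\ \max\ \frac{1}{k\,h^0(kH)}\sum_l \operatorname{ord}_E(f_l),
\]
the maximum being over all bases $\{f_l\}$ of $H^0(M,kH)$. If $A(E)>mS(E)$ for all $E$, then $M$ is K-stable.

\medskip
\noindent(K2) (\cite{LXZ,Xu}.) K-semistability is open in $\mathbb Q$-Gorenstein families. The K-semistable $\mathbb Q$-Fano varieties of given dimension and volume form an Artin stack $\mathfrak M$ of finite type with a projective good moduli space. Its closed points are the K-polystable varieties. The K-stable varieties are the K-polystable ones with finite automorphism group.

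\medskip
\noindent(K3) (\cite{CDS,T15,LXZ}.) A $\mathbb Q$-Fano variety is K-polystable if and only if it has a (weak) K\"ahler--Einstein metric.

\medskip
\noindent(K4) (Druel--Guenancia--P\u aun~\cite{DGP}.) If a $\mathbb Q$-Fano variety $Y$ has a K\"ahler--Einstein metric, then the extension of $T_Y$ by $\OO_Y$ with class $c_1(Y)$ is slope semistable with respect to $-K_Y$.

\medskip
Theorem~\ref{moduli} rests on the next lemma. It says that when the index is large, linearly independent sections are nearly algebraically independent.

\begin{lemma}\label{jets}
Let $Y$ be a K-polystable $\mathbb Q$-Fano variety of dimension $n$. Suppose that $-K_Y\sim mH$ for a Weil divisor $H$, where $m=n+1-s>0$. Let $L\subset H^0(Y,H)$ be a subspace of dimension $\rho$, and let $\delta$ be the transcendence degree of the subalgebra of $\bigoplus_k H^0(Y,kH)$ that it generates. Then
\[
\rho-\delta\leq \frac{s}{m}\,\rho .
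\]
\end{lemma}

{\bf Proof:} We work on $Y_{reg}$, where $H$ is a line bundle, and normalize degrees so that $\deg H=1$. Let $J^jH$ be the bundle of $j$-jets and put $\mathcal A=J^1H\otimes H^{-1}$. This is the extension of $\OO$ by $\Omega^1$ with class $c_1(H)$. By (K3) and (K4) it is semistable, of slope $-\mu$ where $\mu=m/(n+1)$. Its tensor powers are semistable as well, as one sees by restricting to a general complete intersection curve of high degree.

Let $L_j$ be the kernel of $L\otimes\OO\to J^{j-1}H$. Then $L_j=0$ for large $j$, and there are injections
\[
(L\otimes\OO)/L_2\hookrightarrow \mathcal A\otimes H,\qquad
L_j/L_{j+1}\hookrightarrow S^j\Omega^1\otimes H\subset\mathcal A^{\otimes j}\otimes H .
\]
The first sheaf has rank $\delta$ by the Jacobian criterion, and slope at most $1-\mu$. The sheaves $L_j/L_{j+1}$ with $j\geq2$ have total rank $\rho-\delta$ and slopes at most $1-2\mu$. Since $L\otimes\OO$ has degree zero,
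\[
0\leq\delta(1-\mu)+(\rho-\delta)(1-2\mu)=\rho(1-\mu)-\mu(\rho-\delta).
\]
Finally, $(1-\mu)/\mu=s/m$.
\qed

\section{The Limits of Intersections of Quadrics}

The result of this section is the following.

\begin{theorem}\label{limit}
Suppose that $n\geq2s^2+s$. Let $\pi:\mathcal Y\to B$ be a $\mathbb Q$-Gorenstein family of $\mathbb Q$-Fano varieties over a smooth pointed curve $(B,0)$. Assume that the fibers over $B\setminus\{0\}$ are smooth complete intersections of $s$ quadrics in $\mathbb{CP}^N$, and that $Y=\mathcal Y_0$ is K-polystable. Then $Y$ is a complete intersection of $s$ quadrics in $\mathbb{CP}^N$.
\end{theorem}

{\bf Proof:} We first specialize the hyperplane class, as in~\cite[Theorem 3.1]{Liu}. After a finite base change and shrinking $B$, let $\mathcal H$ be the closure of a family of hyperplane sections. The fibers are integral, so we may assume that $m\mathcal H\sim-K_{\mathcal Y/B}$. In particular $\mathcal H$ is $\mathbb Q$-Cartier.

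By inversion of adjunction $\mathcal Y$ is klt. Hence the sheaves $\OO(k\mathcal H)$ are Cohen--Macaulay~\cite[Corollary 5.25]{KM}. Since $\mathcal Y$ is smooth along $Y_{reg}$, they restrict to $\OO_Y(kH)$, where $H$ is a Weil divisor with $mH\sim-K_Y$. By Kawamata--Viehweg vanishing, $H^i(Y,kH)=0$ for $i>0$ and $k\geq0$. Thus $\mathcal R_k=\pi_*\OO(k\mathcal H)$ is locally free and commutes with base change. So the domain
\[
R=\bigoplus_{k\geq0}H^0(Y,kH)
\]
has Hilbert series $(1-t^2)^s/(1-t)^{N+1}$.

Choose a basis $z_0,\dots,z_N$ of $R_1$. The kernel of $S^2\mathcal R_1\to\mathcal R_2$ is a subbundle of rank $s$. Its fiber at $0$ is an $s$-dimensional space $\V$ of quadratic forms, and we get a homomorphism
\[
\varphi:\mathbb C[z_0,\dots,z_N]/(\V)\longrightarrow R .
\]
Our assumption on $n$ means that $m>2s^2$. We apply Lemma~\ref{jets} twice.

First, a nonzero form in $\V$ of rank $\rho$ is an algebraic relation among $\rho$ linearly independent sections. So $1\leq s\rho/m$, and $\rho\geq 2s+1$. The union of the kernels of the nonzero forms in $\V$ therefore has codimension at least $(2s+1)-(s-1)=s+2$ in $\mathbb C^{N+1}$. This union is the locus where the Jacobian matrix of $\V$ has rank less than $s$. Every component of the affine cone defined by $\V$ has codimension at most $s$. It follows that this cone is a complete intersection which is smooth in codimension one. It is then normal and connected. Hence the source of $\varphi$ is a domain of dimension $n+1$, with the same Hilbert series as $R$.

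Second, take $L=R_1$. The image of $\varphi$ has dimension $\delta$, where
\[
N+1-\delta\leq\frac{s}{m}(m+2s)=s+\frac{2s^2}{m}<s+1 .
\]
So $\delta\geq n+1$, and $\varphi$ is injective. By comparing Hilbert series we see that it is an isomorphism. Thus $Y=\operatorname{Proj}R=M_\V$.
\qed

\section{The Wronskian along a Divisor}

In this section and the next, $M$ is a smooth complete intersection of quadrics $F_1,\dots,F_s$, and $n\geq3s$. We write $H=\OO_M(1)$ and $R_k=H^0(M,kH)$.

Let $\kf\supset\mathbb C$ be an algebraically closed field, and let $p\in\kf^{N+1}$ represent a point of $M(\kf)$. Let $\hat T$ be the common kernel of the $dF_j(p)$. The tangent space of $M$ at $p$ is $T=\hat T/\kf p$. The restrictions $F_j|_{\hat T}$ descend to quadratic forms $q_1,\dots,q_s$ on $T$, and we write $q_j(\cdot,\cdot)$ for their bilinear forms. Let $Q\subset T$ be the affine cone defined by the $q_j$. Its projectivization is the variety of lines on $M$ through $p$.

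For a subspace $T'\subset T$ and $1\leq r\leq s$, define the closed cone
\[
\Sigma_r(T')=\Big\{\xi\in Q\ :\ \dim\big\{\eta\in\kf^s:\textstyle\sum_j\eta_jq_j(\xi,T')=0\big\}\geq r\Big\}.
\]

\begin{lemma}\label{tangency}
If $T'$ has codimension $c$, then $\dim\Sigma_r(T')\leq s+c-r$. The cone $Q$ is an integral complete intersection of codimension $s$ in $T$. If $c\leq1$, then $Q\cap T'$ is a reduced complete intersection of codimension $s$ in $T'$.
\end{lemma}

{\bf Proof:} Since $M$ is smooth, $(z,\eta)\mapsto\sum\eta_jdF_j(z)$ defines a morphism from $M\times\mathbb P^{s-1}$ to the dual projective space. It pulls $\OO(1)$ back to the ample bundle $\OO(1,1)$, so it is finite.

We may assume that $\Sigma_r(T')\neq\{0\}$. Consider the pairs $([z],[\eta])$ such that $z\in\hat T$ lifts a nonzero $\xi\in\Sigma_r(T')$ and $\sum\eta_jq_j(\xi,T')=0$. They form a subset of $M\times\mathbb P^{s-1}$ of dimension at least $\dim\Sigma_r(T')+r-1$. Their images annihilate the preimage of $T'$ in $\hat T$, which has codimension $s+c$ in $\kf^{N+1}$. So the images lie in a $\mathbb P^{s+c-1}$, and the inequality follows.

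The Jacobian matrix of the $q_j|_{T'}$ has rank $s$ on $Q\cap T'$ outside $\Sigma_1(T')$. That set has dimension at most $s+c-1$, while all components of $Q\cap T'$ have dimension at least $n-s-c\geq 2s-c$. For $c\leq 1$ we get a generically reduced, hence reduced, complete intersection. For $c=0$ it is also smooth in codimension one, hence normal and integral.
\qed

\medskip
Let $P$ be the ring of polynomials on $T$ and let $I=(q_1,\dots,q_s)$. We put $I^l=P$ for $l\leq0$. By Lemma~\ref{tangency},
\begin{equation}\label{gr}
\bigoplus_{l\geq0}I^l/I^{l+1}=(P/I)[q_1,\dots,q_s]
\end{equation}
is a polynomial ring over the domain $P/I$.

\begin{lemma}\label{leading}
The degree $j$ Taylor terms of the elements of $R_k\otimes\kf$ that vanish to order at least $j$ at $p$ form the space $(I^{j-k})_j$.
\end{lemma}

{\bf Proof:} In an affine chart containing $p$ we have $dF_i(p)(z)=-F_i(z-p)$ on $M$. So the constant $1$, the linear forms on $T$, and the $q_i$ all occur as leading terms of sections of $H$. Taking products of $k$ of them, we see that the space in question contains $(I^{j-k})_j$. By~\eqref{gr},
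\[
\sum_j\dim(I^{j-k})_j=\sum_{\beta\in\mathbb N^s,\ d+|\beta|\leq k}\dim(P/I)_d .
\]
The right hand side is the coefficient of $t^k$ in $(1-t^2)^s/(1-t)^{n+s+1}$, which is $\dim R_k$. So all the inclusions are equalities.
\qed

\medskip
Fix a basis $e_1,\dots,e_n$ of $T$, with dual coordinates $x_1,\dots,x_n$, and integers $a_1\geq\dots\geq a_n\geq0$. Put $|a|=\sum a_l$. The Chow form of $\mathbb P(Q)$ is
\[
\Psi(\ell_1,\dots,\ell_s)=\Res_{c}\big(q_1(\textstyle\sum c_r\ell_r),\dots,q_s(\sum c_r\ell_r)\big),\qquad \ell_r\in T .
\]
It is homogeneous of degree $2^s$ in each $\ell_r$. Give the $l$-th coordinate of each $\ell_r$ the weight $a_l$, and define
\[
\ch(a)=2^{-s}\cdot(\text{the least weight of a monomial of }\Psi).
\]

For $0\neq f\in P$, let $a(f)$ be the least weight of a monomial of $f$, where $x_l$ has weight $a_l$. For a subspace $U\subset P_j$, let $w(U)$ be the sum of the $a(f)$ over a basis of $U$ adapted to this valuation. Mumford's comparison of Hilbert and Chow weights~\cite[Proposition 2.11]{Mu} reads, in our notation,
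\begin{equation}\label{mumford}
\lim_{j\to\infty}\frac{w(P_j)-w(I_j)}{j\dim(P/I)_j}=\frac{|a|-\ch(a)}{n-s}.
\end{equation}

\begin{lemma}\label{asymp}
Let $w_k=\sum_jw\big((I^{j-k})_j\big)$. Then
\[
\limsup_{k\to\infty}\frac{w_k}{k\dim R_k}\leq\frac{|a|+\ch(a)}{n+1}.
\]
\end{lemma}

{\bf Proof:} Choose an admissible flag on $\mathbb P(Q)$, and let $\Gamma\subset\mathbb N^{n-s}$ be the graded Okounkov semigroup of $P/I$. To a nonzero homogeneous $f\in P$ we attach $\nu(f)=(\beta,\gamma)\in\mathbb N^s\times\Gamma$ as follows. Take the leading form of $f$ in~\eqref{gr}, then its lexicographically least monomial $q^\beta$, and then the value $\gamma$ of the coefficient. We have $\deg f=2|\beta|+\deg\gamma$, and all pairs $(\beta,\gamma)$ occur. Up to a linear change of coordinates, $\nu$ records the degree and the valuation of a flag on the blow-up of $\mathbb P(T)$ along $\mathbb P(Q)$.

Let $\phi(\beta,\gamma)$ be the maximum of $a(f)$ over all $f$ with $\nu(f)=(\beta,\gamma)$. Using a basis of $P_j$ adapted to both $\nu$ and $a$, we find
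\[
w_k=\sum_{|\beta|+\deg\gamma\leq k}\phi(\beta,\gamma),\qquad
w(P_j)-w(I_j)=\sum_{\deg\gamma=j}\phi(0,\gamma).
\]
The first sum has $\dim R_k$ terms.

Let $\Phi$ be the concave transform of the filtration defined by $a$ on $P$, extended as a homogeneous function of degree one to the cone spanned by $\mathbb N^s\times\Gamma$. By Boucksom and Chen~\cite[\S1]{BC}, $\Phi$ is concave and bounded on bounded sets, and $\phi\leq\Phi$. Moreover its mean on the slice $2|\beta|+\deg\gamma=1$ equals $\lim w(P_j)/(j\dim P_j)=|a|/n$. Hence its mean on the region $2|\beta|+\deg\gamma\leq1$ is $|a|/(n+1)$.

Both $\nu$ and $a$ are additive on products. Therefore
\[
\phi(\beta,\gamma)\leq\phi(\beta,2\gamma)-\phi(0,\gamma)\leq2\,\Phi(\beta/2,\gamma)-\phi(0,\gamma).
\]
Average this over $|\beta|+\deg\gamma\leq k$, divide by $k$, and let $k\to\infty$. The rescaled points of the semigroup equidistribute in its cone. So the first term on the right tends to $2|a|/(n+1)$. The mean of $\deg\gamma/k$ tends to $(n-s)/(n+1)$. By~\eqref{mumford}, the mean of $\phi(0,\gamma)/k$ then tends to $(|a|-\ch(a))/(n+1)$. Subtracting gives the lemma.
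\qed

\medskip
The main result of this section replaces an arbitrary divisor over $M$ by a system of weights on one tangent space.

\begin{theorem}\label{wronskian}
Let $E$ be a prime divisor over $M$. Then there are a field $\kf$, a point $p$, a basis of $T$ and weights $a$ as above such that
\[
|a|=A(E),\qquad (n+1)S(E)\leq|a|+\ch(a).
\]
\end{theorem}

{\bf Proof:} Let $v=\operatorname{ord}_E$. Let $\OO_v\subset K=\mathbb C(M)$ be its valuation ring, $t$ a uniformizer, and $\kf$ an algebraic closure of the residue field. The morphism $\operatorname{Spec}\OO_v\to M$ gives a point $p\in M(\kf)$.

Let $D$ be the $\OO_v$-module of derivations of $K$ that are logarithmic along $E$. It is free of rank $n$, and
\begin{equation}\label{log}
v(\pa f)\geq v(f)\qquad\text{for }\pa\in D,\ f\in K .
\end{equation}
The determinant of the inclusion $D\subset T_M\otimes\OO_v$ has valuation $A(E)$. By the theory of elementary divisors, there is a basis $e_1,\dots,e_n$ of $T_M\otimes\OO_v$ such that the $\pa_l=t^{a_l}e_l$ form a basis of $D$, with $a_1\geq\dots\geq a_n\geq0$ and $|a|=A(E)$. The $e_l$ reduce to a basis of $T$.

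Fix $k$, and let $\mathcal E_j$ be the kernel of $R_k\otimes\OO_M\to J^{j-1}(kH)$. By Lemma~\ref{leading} these maps have constant rank. So the $\mathcal E_j$ are subbundles, and $\mathcal E_j/\mathcal E_{j+1}$ is a subbundle of $S^j\Omega^1_M(kH)$ whose fiber at $p$ is $(I^{j-k})_j$.

Choose a total order on the monomials of degree $j$ that refines the order by weight. Let $\mathcal B_j$ be the set of exponents of the least monomials of the nonzero elements of $(I^{j-k})_j$. The coefficients of the $x^\alpha$, $\alpha\in\mathcal B_j$, are coordinates on $(I^{j-k})_j$, and
\[
\sum_{\alpha\in\mathcal B_j}a\cdot\alpha=w\big((I^{j-k})_j\big).
\]

Let $\{f_l\}$ be any basis of $R_k$. We regard the $f_l$ as functions by trivializing $H$ near the center of $E$. Put $\pa^\alpha=\pa_1^{\alpha_1}\cdots\pa_n^{\alpha_n}$ and form the Wronskian
\[
W=\det(\pa^\alpha f_l),\qquad\alpha\in\textstyle\bigcup_j\mathcal B_j .
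\]
By~\eqref{log}, $v(W)\geq\sum_lv(f_l)$.

To compute $v(W)$, pass by an invertible matrix over $\OO_v$ to a basis of $R_k\otimes\OO_v$ adapted to the $\mathcal E_j$. The operator $\pa^\alpha$ has order $|\alpha|$ and symbol $t^{a\cdot\alpha}e^\alpha$. Suppose that $\sum f_l\otimes c_l$ lies in $\mathcal E_j\otimes\OO_v$. Then $\sum c_l\,\pa^\alpha f_l$ vanishes for $|\alpha|<j$. For $|\alpha|=j$ it equals $\alpha!\,t^{a\cdot\alpha}$ times the coefficient of $x^\alpha$ in the image in $S^j\Omega^1_M\otimes\OO_v$.

The matrix thus becomes block triangular. After the factors $t^{a\cdot\alpha}$ are removed, the diagonal blocks are invertible over $\OO_v$, by the choice of $\mathcal B_j$. Hence
\[
\sum_lv(f_l)\leq v(W)=w_k ,
\]
and Lemma~\ref{asymp} completes the proof.
\qed

\section{The Estimate of the Chow Weight}

We keep the notation of \S4. Note that $n\geq3s$ means $m>2s$. We begin with an elementary bound for resultants. Let $\mathbb K$ be the field of Puiseux series in $t$ over an algebraically closed field of characteristic zero, with valuation $v$. Call $c\in\mathbb K^s$ \emph{primitive} if $\min_r v(c_r)=0$.

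\begin{lemma}\label{resultant}
Let $g_1,\dots,g_s$ be quadratic forms on $\mathbb K^s$, and let $\lambda_1,\dots,\lambda_s$ be real numbers. Suppose that for each $r$ we have $\min_jv(g_j(c))\leq\lambda_r$ for all primitive $c$ with $c_1=\dots=c_{r-1}=0$. Then
\[
v(\Res(g_1,\dots,g_s))\leq2^{s-1}(\lambda_1+\dots+\lambda_s).
\]
\end{lemma}

{\bf Proof:} We use induction on the number of variables, the case of one variable being clear. The restrictions $g_j'$ to the hyperplane $c_1=0$ satisfy a nonzero homogeneous relation. Normalize it so that the least valuation of a coefficient is zero. After a constant linear change of the $g_j$, which affects neither the hypothesis nor the conclusion, the coefficient of the pure power of $g_s'$ is a unit. Then $v(g_s'(c))\geq\min_{j<s}v(g_j'(c))$ for all $c$.

So $g_1',\dots,g_{s-1}'$ satisfy the hypothesis with $\lambda_2,\dots,\lambda_s$, and by induction their resultant has valuation at most $2^{s-2}(\lambda_2+\dots+\lambda_s)$. Poisson's formula~\cite[Chapter 3, \S3]{CLO} gives
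\[
\Res(g_1,\dots,g_s)=\Res(g_1',\dots,g_{s-1}')^2\prod_cg_s(c),
\]
where $c$ runs over the $2^{s-1}$ common zeros of $g_1,\dots,g_{s-1}$ with $c_1=1$, counted with multiplicity. Each such $c$ is a primitive vector times a scalar of valuation at most zero. Hence $v(g_s(c))\leq\lambda_1$, and the lemma follows.
\qed

\begin{prop}\label{pairing}
For every integer $i$ with $0\leq i\leq m-s$,
\[
\ch(a)\leq G_i(a):=\frac12\sum_{r=1}^s\big(a_{m+1-i-r}+a_{\min(m+1-i-r,\ i+2r-1)}\big).
\]
\end{prop}

{\bf Proof:} Put $b_r=a_{m+1-i-r}$, so that $b_1\leq\dots\leq b_s$. At least $s+i+r-1$ of the weights satisfy $a_l\leq b_r$.

Let $u_{rl}$ be indeterminates, let $\kf'$ be an algebraic closure of $\kf(u_{rl})$, and let $\mathbb K$ be the field of Puiseux series over $\kf'$. The derivations $\pa/\pa u_{rl}$ extend to $\kf'$. They act on $\mathbb K$ coefficientwise, so they do not decrease $v$. A bar will denote reduction to $\kf'$. Define
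\[
\ell_r=\sum_{l=1}^nt^{\max(a_l-b_r,\,0)}\,u_{rl}\,e_l,\qquad r=1,\dots,s .
\]
The $l$-th coordinate of $t^{b_r}\ell_r$ has valuation at least $a_l$. By the definition of $\ch(a)$,
\begin{equation}\label{chres}
\ch(a)\leq\sum_rb_r+2^{-s}\,v(\Psi(\ell_1,\dots,\ell_s)).
\end{equation}

Fix $r$, and let $\xi=\sum_{h\geq r}c_h\ell_h$ with $c$ primitive. Suppose that $\lambda>0$ is a real number with $v(q_j(\xi))\geq\lambda$ for all $j$. We claim that
\begin{equation}\label{claim}
\lambda\leq a_{i+2r-1}-b_r .
\end{equation}
Let $y$ be the largest index with $v(c_y)=0$. We may assume that $c_y=1$. Applying $\pa=\pa/\pa u_{yl}$ to $q_j(\xi)$ gives
\[
v\Big(t^{\max(a_l-b_y,\,0)}q_j(\xi,e_l)+\sum_{h\geq r,\ h\neq y}(\pa c_h)\,q_j(\xi,\ell_h)\Big)\geq\lambda .
\]
Consider the vectors $\eta\in\mathbb K^s$ with $\sum_j\eta_jq_j(\xi,\ell_h)=0$ for all $h\geq r$, $h\neq y$. They form a space of dimension at least $r$. The reductions of its integral vectors form a $\kf'$-space of the same dimension. For an integral $\eta$ in this space we get
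\[
v\Big(\sum_j\eta_jq_j(\xi,e_l)\Big)\geq\lambda-\max(a_l-b_y,0).
\]
The right hand side is positive if $a_l<\lambda+b_r$, since $b_y\geq b_r$. Let $T'\subset T$ be spanned by the $e_l$ with $a_l<\lambda+b_r$. We have shown that $\bar\xi$ is a $\kf'$-point of $\Sigma_r(T')$.

On the other hand,
\[
\bar\ell_y=\bar\xi-\sum_{r\leq h<y}\bar c_h\bar\ell_h ,
\]
and $\bar\ell_y$ has at least $s+i+y-1$ coordinates that are algebraically independent over the field generated by $\kf$ and the other $\bar\ell_h$. The sum involves $y-r$ coefficients $\bar c_h$. So the coordinates of $\bar\xi$ have transcendence degree at least $s+i+r-1$ over $\kf$. Lemma~\ref{tangency} now gives
\[
s+i+r-1\leq\dim\Sigma_r(T')\leq s+\operatorname{codim}T'-r .
\]
Thus at least $i+2r-1$ weights satisfy $a_l\geq\lambda+b_r$. This proves~\eqref{claim}.

By the claim, Lemma~\ref{resultant} applies to $g_j(c)=q_j(\sum c_h\ell_h)$ with $\lambda_r=\max(a_{i+2r-1}-b_r,0)$. Together with~\eqref{chres} this gives
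\[
\ch(a)\leq\sum_r\big(b_r+\tfrac12\lambda_r\big)=G_i(a).
\]
\qed

\medskip
We now average these inequalities.

\begin{theorem}\label{chow}
If $a\neq0$, then $\ch(a)<\dfrac sm\,|a|$.
\end{theorem}

{\bf Proof:} For $0\leq i\leq\lceil m/2\rceil-s$, define $\pi_i>0$ by
\[
\pi_0+\dots+\pi_i=\min(s+i,\ m/2).
\]
Then $\sum\pi_i=m/2$. For $1\leq l\leq m$, let $\mathbf 1_l$ be the weight vector with $l$ ones followed by zeros, and put $\tau_l=\frac2s\sum_i\pi_iG_i(\mathbf 1_l)$. We have $\tau_m=m$. Set $i_0=\lfloor m/2\rfloor-s+1\geq1$. We first show that
\begin{equation}\label{tau}
\tau_l\leq l\ \text{ for all } l,\qquad \tau_l<l\ \text{ for }i_0<l\leq m-2 .
\end{equation}

Suppose that $l\leq m/2$. All the indices $m+1-i-r$ that occur exceed $m/2$. With $J=\min(s,\lceil l/2\rceil)$ we therefore get
\[
\tau_l=\frac1s\sum_{r=1}^J\min\Big(s+l+1-2r,\frac m2\Big)\leq\frac{J(s+l-J)}s=l-\frac{(s-J)(l-J)}s\leq l .
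\]
If $l>i_0$, then $s+l-1>m/2$, and the term $r=1$ makes the first inequality strict.

Suppose that $l>m/2$. Put $j=m-l$ and $J=\min(s,j)$. The second terms in the $G_i$ contribute at most $m/2$ to $\tau_l$. The first term vanishes exactly when $i+r\leq j$. So
\[
\tau_l\leq m-\frac1s\sum_{r=1}^J\min\Big(s+j-r,\frac m2\Big)\leq m-\frac{J\max(s,j)}s=l .
\]
Since $m/2>\max(s,j)$, the second inequality is strict when $j\geq2$. This proves~\eqref{tau}.

Each $G_i$ is linear in $a_1,\dots,a_m$. Hence Proposition~\ref{pairing} and~\eqref{tau} give
\begin{equation}\label{average}
\frac ms\ch(a)\leq\frac2s\sum_i\pi_iG_i(a)=\sum_{l=1}^ma_l-\sum_{l=1}^{m-1}(a_l-a_{l+1})(l-\tau_l)\leq|a| .
\end{equation}

Assume now that $\ch(a)=s|a|/m$. By~\eqref{average} and~\eqref{tau}, we have $a_l=0$ for $l>m$, and $a_{i_0+1},\dots,a_{m-1}$ have a common value $\theta$. Put
\[
\varepsilon=\theta-a_m,\qquad u=\sum_{l<m}(a_l-\theta),\qquad u'=\sum_{r=1}^s(a_{2r-1}-\theta).
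\]
Then $|a|=m\theta+u-\varepsilon$ and $u'\leq u-(a_2-\theta)$. All indices in $G_{i_0}$ lie between $i_0+1$ and $m-1$, so $G_{i_0}(a)=s\theta$. Proposition~\ref{pairing} then gives $u\leq\varepsilon$. Also $G_0(a)=s\theta+\frac12(u'-\varepsilon)$, which gives
\[
\tfrac12(u'-\varepsilon)\geq\tfrac sm(u-\varepsilon).
\]
As $s/m<1/2$, it follows that $u=\varepsilon$ and $a_2=\theta$. Therefore
\[
a=(\theta+\varepsilon,\theta,\dots,\theta,\theta-\varepsilon,\underbrace{0,\dots,0}_{s-1}),\qquad\ch(a)=s\theta>0 .
\]

Let $T'$ be spanned by the $e_l$ with $a_l\leq\theta$, and let $T''$ be spanned by those with $a_l<\theta$. Then $T'$ has codimension $c\leq1$, and $\dim T''=s-1+c>c$. By Lemma~\ref{tangency}, $Q'=Q\cap T'$ is a reduced complete intersection. Its Chow form is the restriction of $\Psi$ to $(T')^s$. Each monomial of this restriction has degree $2^ss$ and weight at least $2^ss\theta$. So it involves only coordinates of weight $\theta$.

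A vector $\xi\in T'$ lies in $Q'$ if and only if $\Psi(\xi,\ell_2,\dots,\ell_s)=0$ for all $\ell_r\in T'$. Hence $Q'$ is invariant under translation by $T''$. In particular $T''\subset Q'$, and for $\xi\in T''$ the linear forms $q_j(\xi,\cdot)$ vanish on $Q'$. The ideal of $Q'$ in $T'$ is generated by quadrics, so these forms vanish on $T'$. Thus $T''\subset\Sigma_s(T')$. But $\dim\Sigma_s(T')\leq c$ by Lemma~\ref{tangency}, a contradiction.
\qed

\medskip
We can now prove the two main theorems.

\medskip
{\bf Proof of Theorem~\ref{smooth}:} Let $E$ be a prime divisor over $M$. By Theorems~\ref{wronskian} and~\ref{chow},
\[
(n+1)S(E)<\Big(1+\frac sm\Big)A(E)=\frac{n+1}mA(E).
\]
Now apply (K1) and (K3).
\qed

\medskip
{\bf Proof of Theorem~\ref{moduli}:} Let $U\subset\Gr$ be the set of $\V$ for which $M_\V$ is a K-semistable $\mathbb Q$-Fano variety of dimension $n$. It is open by (K2). Since $2s^2+s\geq3s$, it contains all smooth complete intersections, by Theorem~\ref{smooth}.

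The morphism $\mathfrak U=[U/PGL_{N+1}]\to\mathfrak M$ is an open immersion, by the usual deformation argument. Indeed, $H^1(\OO(k))=H^2(\OO(k))=0$ on $M_\V$ for all $k$. So in any flat deformation of $M_\V$, \'etale locally on the base, the bundle $\OO(1)$ extends uniquely, and its sections and the $s$ quadratic equations extend too. The deformation is thus a family of complete intersections of quadrics. Since $\operatorname{Pic}M_\V$ is torsion free, isomorphisms between such families are projective transformations.

We claim that $\mathfrak U$ is also closed. A closed point of its closure is a K-polystable variety which is a limit, over a curve, of smooth complete intersections. It lies in $\mathfrak U$ by Theorem~\ref{limit}. Every point of the closure specializes to a closed point, and $\mathfrak U$ is open, so the claim follows. This proves (1), and it shows that $\mathfrak U$ is a connected component of $\mathfrak M$.

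Let $Z$ be the good moduli space of $\mathfrak U$; see~\cite{Al} for the properties used below. It is projective by (K2). It has positive dimension, because the smooth members are K-stable and $\dim\Gr>\dim SL_{N+1}$. Let $\Lambda$ be an ample line bundle on $Z$. The group $\operatorname{Pic}U$ is generated by the Pl\"ucker bundle, and $SL_{N+1}$-linearizations are unique. So $\Lambda$ pulls back to $\OO_U(j)$ for some $j$.

If $\Gr\setminus U$ contained a divisor, then $\operatorname{Pic}U$ would be finite and $\Lambda$ would be torsion, which is impossible. So $\Gr\setminus U$ has codimension at least two, and
\[
H^0(Z,\Lambda^k)=H^0(\Gr,\OO(jk))^{SL_{N+1}}\qquad\text{for all }k\geq0 .
\]
It follows that $j>0$ and $Z=\Gr/\!\!/SL_{N+1}$.

Let $\sigma$ be one of these sections, with $k>0$. Its nonvanishing locus $Z_\sigma$ is affine, hence so is $U_\sigma$. The complement of $U_\sigma$ in the smooth affine variety $\Gr_\sigma$ has codimension at least two, so $U_\sigma=\Gr_\sigma$. Taking the union over all $\sigma$, we get $U=\Gr^{ss}$. This proves (3) and the semistable case of (2). On both sides, the polystable points are the closed points of the stack, and the stable points are the closed points with finite stabilizer. This gives the rest of (2).
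\qed

\medskip
Corollary~\ref{futcor} follows from Theorem~\ref{moduli}, the Hilbert--Mumford criterion and (K3).

\section{Examples}

In this section $n\geq2s^2+s$, and we use Theorem~\ref{moduli} to decide the K-semistability of some singular varieties. For a basis $F_1,\dots,F_s$ of $\V$, the discriminant $\Delta_\V(\eta)=\det(\sum\eta_jF_j)$ is a form of degree $N+1$ in $s$ variables.

\begin{cor}\label{disc}
If $\Delta_\V$ is nonzero and $SL_s$-semistable, then $M_\V$ is a K-semistable $\mathbb Q$-Fano complete intersection.
\end{cor}

{\bf Proof:} A homogeneous $SL_s$-invariant of $\Delta_\V$ is an $SL_s\times SL_{N+1}$-invariant of $(F_1,\dots,F_s)$. So $\V$ is semistable.
\qed

\begin{ex}
Let $s=3$ and $n\geq21$. An unstable plane curve of degree $d$ has a point of multiplicity greater than $d/3$. So if the discriminant of a net of quadrics is a curve whose points have multiplicity at most $(N+1)/3$, then the base locus of the net is K-semistable. The curve may be reducible or nonreduced.
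\end{ex}

\begin{ex}\label{diagonal}
Let $F_j=\sum_{i=0}^Nc_{ji}z_i^2$, and let $c_0,\dots,c_N\in\mathbb C^s$ be the columns of the coefficient matrix. Then $M_\V$ is a K-semistable $\mathbb Q$-Fano complete intersection if and only if, for $0\leq d<s$, every $d$-dimensional subspace of $\mathbb C^s$ contains at most $d(N+1)/s$ of the $c_i$.

Indeed, this condition says that $\Delta_\V=\prod_i(\eta\cdot c_i)$ is semistable~\cite[Chapter 3]{GIT}, so it is sufficient by Corollary~\ref{disc}. Conversely, suppose that a $d$-dimensional subspace contains $u$ columns. Then $s-d$ independent members of $\V$ omit the corresponding variables. Give these variables weight $0$ and the others weight $1$. The Hilbert--Mumford inequality gives $2(s-d)\leq2s(N+1-u)/(N+1)$, which is the stated bound on $u$.
\end{ex}

\begin{ex}
Let $F_1,\dots,F_s$ be nondegenerate forms in disjoint sets of $\rho_1,\dots,\rho_s\geq3$ variables, with $\sum\rho_j=N+1$. Let $X_j$ be the traceless part of the Euler field of the $j$-th set. By~\eqref{lu},
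\[
F(X_j)=\frac{2^sm^n}{n+1}\,\big(s\rho_j-(N+1)\big).
\]
By Example~\ref{diagonal}, $M_\V$ is K-semistable exactly when all these invariants vanish. In that case each $F_j$ has rank $m/s+2$. So the lower bound $m/s$ for the rank, used in the proof of Theorem~\ref{limit}, is sharp up to an additive constant.
\end{ex}

\end{document}
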